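\documentclass[12pt]{article}

\usepackage{a4wide,amsmath,amssymb,amsthm,enumerate}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\p}{\partial}
\newcommand{\om}{\omega}
\newcommand{\x}{\times}
\renewcommand{\H}{\mathrm{H}}
\newcommand{\QH}{\mathrm{QH}}
\newcommand{\Cont}{\mathrm{Cont}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\pt}{\mathrm{pt}}
\newcommand{\ft}{\mathrm{ft}}
\newcommand{\stab}{\mathrm{st}}
\newcommand{\vir}{\mathrm{vir}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\VV}{\mathcal{V}}
\newcommand{\Mbar}{\overline{\mathcal{M}}}

\newtheorem{thm}{\sc Theorem}[section]
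\newtheorem{cor}[thm]{\sc Corollary}
\newtheorem{lem}[thm]{\sc Lemma}
\newtheorem{prop}[thm]{\sc Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{\sc Remark}
\numberwithin{equation}{section}

\title{Orderability of prequantization spaces over\\ arbitrary closed symplectic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study orderability and translated points on prequantization spaces, with no monotonicity assumption on the base. We prove that such a space is orderable, and that every contactomorphism isotopic to the identity has translated points, if the fiber circle is not contractible or if the Euler class is not a unit in quantum cohomology. A finer criterion involving the powers of the inverse shows that the Euler class can be a unit even when the space is orderable. We also determine exactly which prequantization spaces of dimension five are orderable.
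\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $(M,\om)$ be a closed connected symplectic manifold of dimension $2n$, and let
\[
\wp:E\longrightarrow M
\]
be a Hermitian line bundle whose first Chern class $e\in\H^2(M;\Z)$ is an integral lift of $-[\om]$. The unit circle bundle $\Sigma\subset E$ has a connection form $\alpha$ with $d\alpha=\wp^*\om$. The contact manifold $(\Sigma,\xi=\ker\alpha)$ is called a prequantization space. Bundles with Chern class $-m[\om]$ are included, since $\om$ may be replaced by $m\om$.

Following \cite{EP00}, we call $\Sigma$ \emph{orderable} if $\Cont_0(\Sigma,\xi)$ contains no contractible positive loop. A \emph{discriminant point} of a contactomorphism $\varphi$ is a fixed point $x$ with $(\varphi^*\alpha)_x=\alpha_x$. A \emph{translated point} with respect to a contact form \cite{San12} is a discriminant point of $\varphi$ followed by the Reeb flow of that form for some time. We say that $\Sigma$ has the \emph{crossing property} if every smooth family $\{h^\tau_t\}_{\tau,t\in[0,1]}$ of contact Hamiltonians with $h^0<0<h^1$ has a member $h^\tau$ whose time-one map has a discriminant point.

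Albers and Kang \cite[Theorem 1.1]{AK23} constructed a Rabinowitz Floer homology of $(E,\Sigma)$ which vanishes exactly when quantum multiplication by $e$ is invertible over $\Z$. They deduced that $\Sigma$ is orderable, and that translated points exist for the form $\alpha$, when it is not invertible. For this they assume that $\om$ vanishes on $\pi_2(M)$, or that $c_1^{TM}=\lambda\om$ on $\pi_2(M)$ with $\lambda$ outside a certain interval. Our aim is to remove such assumptions on $M$, and to find out whether the criterion is sharp.

We write $\QH(M;\Q)$ for the quantum cohomology of $M$. Its elements are the sums $\sum_{A\in\H_2(M;\Z)}\gamma_AT^A$ with $\gamma_A\in\H^*(M;\Q)$ that have finitely many terms below every level of $\om$. The product is denoted by $*$, and powers of $e$ are quantum powers. The valuation
\[
\mathfrak v\Big(\sum\gamma_AT^A\Big):=\min\{\om(A)\mid\gamma_A\neq0\}\in\Z\cup\{+\infty\}
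\]
satisfies $\mathfrak v(a*b)\geq\mathfrak v(a)+\mathfrak v(b)$. If $M$ is semipositive in the sense of \cite{MS12}, the sums with $\gamma_A\in\H^*(M;\Z)/\mathrm{torsion}$ form a subring $\QH(M;\Z)$.

\subsection*{Criteria for orderability}

\begin{thm}\label{thm:main}
Let $\Sigma$ be a prequantization space over any closed connected symplectic manifold $(M,\om)$. Suppose that one of the following holds.
\begin{enumerate}[(a)]
\item There are an $\om$-compatible almost complex structure $j$, a point $p\in M$, and an integer $m\geq2$ which divides the area of every genus zero $j$-holomorphic stable map through $p$.
\item Either $e$ is not invertible in $\QH(M;\Q)$, or it is invertible and $\mathfrak v(e^{-k})\leq-k$ for infinitely many $k\geq1$.
\item $M$ is semipositive and $e$ is not invertible in $\QH(M;\Z)$.
\end{enumerate}
Then $\Sigma$ has the crossing property. In particular, $\Sigma$ is orderable, and every $\varphi\in\Cont_0(\Sigma,\xi)$ has a translated point with respect to every contact form for $\xi$.
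\end{thm}

\begin{cor}\label{cor:main}
The conclusion of Theorem \ref{thm:main} holds in each of the following cases.
\begin{enumerate}[(i)]
\item $\om(\pi_2(M))\neq\Z$, or equivalently the fibers of $\Sigma\to M$ are not contractible in $\Sigma$. This includes every Euler class that is divisible by an integer $m\geq2$.
\item $M$ is not symplectically uniruled.
\item For some compatible $j$, all $j$-holomorphic spheres satisfy $c_1^{TM}\leq\om$. This includes the case that $c_1^{TM}=\lambda\om$ on $\pi_2(M)$ with $\lambda\leq1$.
\item $n$ is even and $M$ contains a Lagrangian sphere.
\end{enumerate}
\end{cor}

\subsection*{Sharpness}

Over four-dimensional bases these criteria solve the orderability problem.

\begin{thm}\label{thm:five}
Let $\dim M=4$. Then $\Sigma$ is non-orderable if and only if $(M,\om)$ is one of the following.
\begin{enumerate}[(a)]
\item $\CP^2$ with lines of area one.
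\item An $S^2$-bundle over a surface with symplectic fibers of area one, other than $S^2\x S^2$ with both factors of area one.
\end{enumerate}
In all other cases $\Sigma$ has the crossing property.
\end{thm}

In view of \cite{AK23}, one might expect that $\Sigma$ is orderable if and only if $e$ is not a quantum unit over $\Z$. This is false.

\begin{prop}\label{prop:example}
There is a projective manifold $M$ of complex dimension four, with integral quantum product, and an orderable prequantization space over $M$ whose Euler class is invertible in $\QH(M;\Z)$.
\end{prop}

\begin{rem}
$ $
\begin{enumerate}[(a)]
\item The closest result after \cite{AK23} is due to Bae, Kang, and Kim \cite{BKK24}. They prove orderability, and the existence of translated points for all contact forms, when $e$ is not primitive and every $A\in\pi_2(M)$ of positive area has $c_1^{TM}(A)\geq2$ or $c_1^{TM}(A)\leq2-n$. They credit Albers, Shelukhin, and Zapolsky with an earlier proof of such results. Cant, Kilgore, and Zhang \cite{CKZ26} treat non-primitive classes over aspherical bases by equivariant Floer cohomology. Certain toric bases were handled with generating functions in \cite{Giv90,BZ15,GKPS21,Ter21}.

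\item We do not construct a Floer homology or spectral invariants. Thus it is part (e) of \cite[Theorem 1.1]{AK23}, on orderability and translated points, that we extend. In Theorem \ref{thm:main}.(c) torsion is divided out, as in \cite{MS12}, whereas \cite{AK23} keeps it. We do not know whether the conditions of Theorem \ref{thm:main} cover all orderable cases when $\dim M\geq6$.

\item The non-orderability statements in Theorem \ref{thm:five} are deduced from theorems of Eliashberg--Kim--Polterovich \cite{EKP06} and Hedicke--Shelukhin \cite{HeS24}.

\item The proof of Theorem \ref{thm:main} uses only closed genus zero curves in a closed manifold. The facts about their virtual classes that we quote are listed in Section \ref{sec:facts}. Several ideas come from elsewhere. The role of the discriminant goes back to Givental \cite{Giv90}. Turning a loop into a connection over $S^2$ with controlled curvature is due to Polterovich \cite{Pol96}. Slow deformations that avoid the discriminant are familiar from contact Floer theory, see \cite{UZ22,CKZ26}. Replacing bubbles by zeros of a section imitates Givental's map from graph spaces to linear models \cite{Giv96}, and Lemma \ref{lem:divisor} is a relative of the divisor relations in \cite{LP04}.
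\end{enumerate}
\end{rem}

\section{A coercive Cauchy--Riemann operator}\label{sec:coercive}

\subsection{The crossing property}

\begin{lem}\label{lem:crossing}
If $\Sigma$ has the crossing property, then it is orderable, and every $\varphi\in\Cont_0(\Sigma,\xi)$ has a translated point with respect to every contact form.
\end{lem}
\begin{proof}
Suppose that $\{\psi^\tau_t\}$ is a smooth homotopy of based loops from the constant loop to a positive loop. Let $\phi^t$ be the Reeb flow of $\alpha$. For small $\epsilon>0$, the isotopy $t\mapsto\phi^{-\epsilon t}\psi^\tau_t$ is negative for $\tau=0$ and positive for $\tau=1$. Its time-one map is always $\phi^{-\epsilon}$, which has no fixed point. This contradicts the crossing property.

Now let $\phi^t$ be the Reeb flow of any positive contact form, and let $\varphi_t$ be an isotopy ending at $\varphi$ with Hamiltonian $h_t$ for that form. The Hamiltonian of $\phi^{ct}\varphi_t$ is $c+h_t\circ\phi^{-ct}$. It is negative for $c\ll0$ and positive for $c\gg0$. Hence some $\phi^c\varphi$ has a discriminant point.
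\end{proof}

\emph{From here to the end of Section \ref{sec:virtual}, we assume that $\Sigma$ does not have the crossing property.} We will show that (a), (b), and (c) in Theorem \ref{thm:main} all fail.

\subsection{The estimate}

Let $E^\x$ be the complement of the zero section and $r$ the radial coordinate. We extend $\alpha$ to $E^\x$ invariantly under scaling. The form $\pi r^2\alpha$ is smooth on $E$, and $\Omega:=d(\pi r^2\alpha)$ makes $E^\x$ the symplectization of $\Sigma$. A contact Hamiltonian $h$ gives the function $H=\pi r^2h$ and the vector field $X_H$ with $dH=\Omega(\cdot,X_H)$. The flow of $X_H$ commutes with positive scalings and lifts the contact isotopy. Its fixed points are the points above discriminant points.

Fix any $\om$-compatible $j$. The connection splits $TE$, and $J_E:=i\oplus j$ is an almost complex structure. On $E^\x$ we use the metric $\Omega(\cdot,J_E\cdot)$. A vector at $x$ with horizontal part $v\in TM$ and vertical part $cx$, $c\in\C$, has squared length
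\begin{equation}\label{eq:metric}
r(x)^2\big(\pi|v|^2+|c|^2\big)\,.
\end{equation}
We give $S^2=\C\cup\{\infty\}$ the round metric of area one and write $\|\cdot\|$ for $L^2$-norms. A smooth map $u:S^2\to E$ is \emph{admissible} if it meets the zero section at finitely many points of $S^2$. We put $|u|:=r\circ u$.

\begin{prop}\label{prop:coercive}
There are a smooth section $Y$ of $\Lambda^{0,1}S^2\otimes_\C TE$ over $S^2\x E^\x$, invariant under positive scalings, and a constant $C_0$ such that every admissible $u$ satisfies
\begin{equation}\label{eq:coercive}
\|u\|\leq C_0\,\|\bar\p_{J_E}u-Y(u)\|\,.
\end{equation}
\end{prop}
\begin{proof}
Take a family $h^\tau_t$ that violates the crossing property. We reparametrize time so that it vanishes near $t=0,1$, and then add $\epsilon(2\tau-1)$. Having no discriminant point is a $C^1$-open condition. So for small $\epsilon>0$ we obtain a violating family that is $1$-periodic in $t$. Put $H^\tau_t=\pi r^2h^\tau_t$.

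We claim that there is $C$, independent of $\tau$, such that every loop $x:S^1\to E^\x$ satisfies
\begin{equation}\label{eq:loop}
\max r(x)\leq C\int_0^1|\dot x-X_{H^\tau}(x)|\,dt\,.
\end{equation}
Let $\Psi_t$ be the flow of $X_{H^\tau}$ and $y(t):=\Psi_t^{-1}(x(t))$. By homogeneity and compactness, $d\Psi_t^{\pm1}$ and $(r\circ\Psi_t)/r$ are uniformly bounded. Thus the length of $y$ is at most a constant times the integral in \eqref{eq:loop}. The path $y$ joins $x(0)$ to $\Psi_1^{-1}(x(0))$. Since $\Psi_1$ has no fixed point, the distance between these points is at least $c\,r(x(0))$ with a uniform $c>0$. As $r$ is $1$-Lipschitz, $r(y(t))$ is bounded by $1+1/c$ times the length of $y$. This gives \eqref{eq:loop}.

Write $z=e^{2\pi(s+it)}$. For $L>0$ we define
\[
H_{s,t}:=\begin{cases}
e^{4\pi s}H^0_t& s\leq0\,,\\
H^{s/L}_t& 0\leq s\leq L\,,\\
e^{-4\pi(s-L)}H^1_t& s\geq L\,.
\end{cases}
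\]
For admissible $u$ we have, almost everywhere,
\[
\Omega(\p_su,\p_tu-X_H)\,ds\wedge dt=d\big(u^*(\pi r^2\alpha)-H(u)\,dt\big)+(\p_sH)(u)\,ds\wedge dt\,.
\]
The exact term integrates to zero. Therefore
\begin{equation}\label{eq:energy}
\int\big|\p_su+J_E(\p_tu-X_H)\big|^2dsdt=\int\Big(|\p_su|^2+|\p_tu-X_H|^2-2(\p_sH)(u)\Big)dsdt\,.
\end{equation}
On $[0,L]$ we have $|\p_sH|\leq C'r^2/L$. We fix $L$ so large that, by \eqref{eq:loop}, this part of the right-hand side is at least a positive multiple of $\int_{[0,L]\x S^1}|u|^2$. Outside $[0,L]$, the inequalities $h^0<0<h^1$ give $-\p_sH\geq c'e^{-4\pi|s|}r^2$ with $c'>0$. The form $e^{-4\pi|s|}ds\wedge dt$ is comparable to the area form of $S^2$. Hence \eqref{eq:coercive} holds for $Y_0:=(X_H\otimes dt)^{0,1}$.

The section $Y_0$ extends continuously by zero over $z=0,\infty$. Approximating it on $S^2\x\Sigma$, we find a smooth scale-invariant $Y$ with $|Y-Y_0|\leq\delta r$. For small $\delta$ the error is absorbed by the left-hand side of \eqref{eq:coercive}.
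\end{proof}

\section{Finite-dimensional reduction}\label{sec:reduction}

The equation $\bar\p_{J_E}u=Y(u)$ couples a map to $M$ with a section of $E$ along that map. We decouple the two by introducing a finite-dimensional parameter.

\subsection{A family of graphs}

We embed $E$ isometrically as a subbundle of $M\x\C^N$. Let $P_q:\C^N\to E_q$ be the orthogonal projection. When a map $u:S^2\to E$ is regarded as a map to $\C^N$, we write $\mathbf u$. By homogeneity, $|d\mathbf u|$ is bounded by a constant times $|du|$.

At $x\in E^\x$, let $Y^{\rm h}(z,x)$ and $Y^{\rm v}(z,x)\,x$ be the horizontal and vertical parts of $Y$. The forms $Y^{\rm h}$ and $Y^{\rm v}$ take values in $TM$ and $\C$, and they are homogeneous of degree zero. Choose a smooth $\chi:\R\to[0,1]$ which is $0$ on $(-\infty,1]$ and $1$ on $[2,\infty)$. For $(z,q,w)\in S^2\x M\x\C^N$ put
\[
\nu^{\rm h}(z,q,w):=\chi(|P_qw|)\,Y^{\rm h}(z,P_qw)\,,\qquad \nu^{\rm v}(z,q,w):=\chi(|P_qw|)\,Y^{\rm v}(z,P_qw)\,.
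\]
These are smooth and bounded. Given $\sigma:S^2\to\C^N$, we consider the equations
\begin{align}
\bar\p_jq&=\nu^{\rm h}(z,q,\sigma(z))+\eta\,,\label{eq:base}\\
(\nabla u)^{0,1}&=\nu^{\rm v}(z,q,\sigma(z))\,u\,,\label{eq:fiber}
\end{align}
for $q:S^2\to M$ and a section $u$ of $q^*E$. Here $\eta$ is an error term with $|\eta|\leq1$. For fixed $\sigma$ and $q$, equation \eqref{eq:fiber} defines a holomorphic structure on $q^*E$. In particular, nonzero solutions are admissible.

\begin{lem}\label{lem:estimates}
There are constants $C_1,C_2\geq1$, independent of $\sigma$, $q$, and $\eta$, such that all solutions of \eqref{eq:base} and \eqref{eq:fiber} satisfy
\[
\|d\mathbf u\|\leq C_1\|u\|\,,\qquad \|u\|\leq C_2\big(\|\mathbf u-\sigma\|+\|\eta\|_{L^\infty}\|u\|+1\big)\,.
\]
\end{lem}
\begin{proof}
By \eqref{eq:metric}, $|\bar\p_{J_E}u|\leq C|u|$. The identity \eqref{eq:energy} with $H=0$ bounds $\|du\|$ by a multiple of $\|\bar\p_{J_E}u\|$. This proves the first inequality.

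Let $f$ be $Y^{\rm h}$ or $Y^{\rm v}$, and put $w:=P_q\sigma$ at a given point, so that $|u-w|\leq|\mathbf u-\sigma|$. If $|w|\geq2$, then
\[
|u|\,|f(u)-f(w)|\leq C|u|\,\Big|\frac{u}{|u|}-\frac{w}{|w|}\Big|\leq2C|u-w|\,.
\]
If $|w|\leq2$, then $|u|\,|f(u)-\chi(|w|)f(w)|\leq C|u|\leq C(|u-w|+2)$. By \eqref{eq:metric}, it follows that $|\bar\p_{J_E}u-Y(u)|\leq C'(|\mathbf u-\sigma|+|\eta||u|+1)$. Now apply \eqref{eq:coercive}.
\end{proof}

Put $\epsilon:=1/(4C_2)$. Let $V\subset L^2(S^2,\C^N)$ be the sum of the eigenspaces of the Laplacian with eigenvalue at most $(C_1/\epsilon)^2$, and let $\Pi$ be the orthogonal projection to $V$. By Lemma \ref{lem:estimates}, every solution satisfies $\|\mathbf u-\Pi\mathbf u\|\leq\epsilon\|u\|$. Hence $\Pi\mathbf u\neq0$ if $u\neq0$. Moreover,
\begin{equation}\label{eq:bound}
|\eta|\leq\epsilon\ \text{ and }\ \sigma=\Pi\mathbf u\qquad\Longrightarrow\qquad\|\sigma\|\leq\|u\|\leq2C_2\,.
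\end{equation}

Let $\varrho:=2C_2+1$. We choose a complex torus $\T=V/\text{lattice}$ in which the ball $\{\|\sigma\|\leq\varrho+1\}$ embeds, and a smooth map $\T\to V$, $\tau\mapsto\sigma_\tau$, which is the identity on this ball. Let $U\subset\T$ be a small closed ball about $0$ on which $|\sigma_\tau|\leq1$ pointwise. We take a smooth term $\eta=\eta(\tau,z,q)$ with $|\eta|\leq\epsilon$ that vanishes for $\tau\in U$. Outside Section \ref{sec:semipositive} one may take $\eta=0$. On
\[
X:=\T\x S^2\x M
\]
we define an almost complex structure by
\[
J(\hat\tau,\hat z,\hat q):=\big(i\hat\tau,\ i\hat z,\ j\hat q-2j(\nu^{\rm h}(z,q,\sigma_\tau(z))+\eta)\hat z\big)\,.
\]
It is tamed by a product symplectic form that gives $S^2$ large area. The projections to $\T$ and $S^2$ are holomorphic. The graph of $q$ in $\{\tau\}\x S^2\x M$ is $J$-holomorphic exactly when $q$ solves \eqref{eq:base} with $\sigma=\sigma_\tau$.

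\subsection{Lines of sections}

Let $B\in\H_2(M;\Z)$ satisfy
\[
\ell=\ell(B):=-\om(B)\geq0\,.
\]
We write $\NN_B$ for the compact space of unmarked genus zero stable $J$-holomorphic maps in the class $\beta_B:=[S^2]+B$. By Gromov compactness, only finitely many of these spaces are nonempty.

An element $x\in\NN_B$ lies over a point $\tau\in\T$. It consists of the graph of a solution $q$ of \eqref{eq:base}, which we call the principal component, and of trees of $j$-holomorphic spheres over finitely many points of $S^2$. Let $d_x(z)\geq0$ be the total $\om$-area of the spheres over $z$. We call $z$ a bubble point if $d_x(z)>0$. For $\tau\in U$ the map $q$ is $j$-holomorphic, and $\om(B)\leq0$ forces
\begin{equation}\label{eq:constant}
B=0\,,\qquad q\text{ is constant}\,,\qquad d_x=0\,.
\end{equation}

The bundle $q^*E$ has degree $\ell+\sum_zd_x(z)$. Let $0\leq i\leq\ell$, and let $\Delta\in\CP^i$ be an effective divisor of degree $i$ on $S^2$. We define $\LL(x,\Delta)$ to be the complex line spanned by a solution of \eqref{eq:fiber} with divisor
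\begin{equation}\label{eq:divisor}
\sum_zd_x(z)[z]+\Delta+(\ell-i)[0]\,.
\end{equation}

\begin{lem}\label{lem:continuity}
The line $\LL(x,\Delta)\subset L^2(S^2,\C^N)$ depends continuously on $(x,\Delta)\in\NN_B\x\CP^i$. Away from the support of \eqref{eq:divisor}, the convergence of sections is in $C^\infty_{loc}$.
\end{lem}
\begin{proof}
Let $(x_k,\Delta_k)\to(x,\Delta)$, and choose $u_k\in\LL(x_k,\Delta_k)$ of norm one. By Lemma \ref{lem:estimates} and Rellich's theorem, a subsequence of $\mathbf u_k$ converges in $L^2$ to some $\mathbf u$ of norm one. Away from the bubble points of $x$, the maps $q_k$ converge to $q$ in $C^\infty_{loc}$. There $u_k$ converges in $C^\infty_{loc}$ by elliptic regularity, and $u$ solves \eqref{eq:fiber}. The singularities of $u$ are removable, because it is in $L^2$.

Let $D$ be a small disk about a point in the support of \eqref{eq:divisor}, with $u\neq0$ on $\p D$. By Stokes' theorem, the number of zeros of $u$ in $D$ is $\int_{\p D}u^*\alpha-\int_Dq^*\om$. The same formula for $u_k$ gives
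\[
\int_{\p D}u_k^*\alpha=\Big(\int_Dq_k^*\om+\sum_{z\in D}d_{x_k}(z)\Big)+\deg\big(\Delta_k+(\ell-i)[0]\big)\big|_D\,.
\]
The first bracket is the $\om$-area of the part of $x_k$ over $D$. It converges to the corresponding area for $x$. Passing to the limit, we see that $u$ vanishes at the center of $D$ to the order prescribed by \eqref{eq:divisor}. For degree reasons $u$ has no other zeros. Hence $u$ spans $\LL(x,\Delta)$.
\end{proof}

For $i=0$ we obtain a line bundle $\LL_B\to\NN_B$. From now on, the cohomology of moduli spaces is \v Cech cohomology, and we often omit pullbacks from the notation. We put
\[
\kappa_B:=c_1(\LL_B)\in\H^2(\NN_B;\Z)\,.
\]
Multiplying sections by polynomials in $1/z$ of degree at most $i$ identifies the line bundle $\LL(\cdot,\cdot)$ over $\NN_B\x\CP^i$ with $\LL_B\boxtimes\OO(-1)$.

\subsection{A divisibility relation}

In $\T\x\mathbb P(V)$ we consider the compact submanifold with boundary
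\[
I:=\{(\sigma,l)\mid\sigma\in l\,,\ \|\sigma\|\leq\varrho\}\,,
\]
and we put $Q:=(\T\x\mathbb P(V))\setminus\p I$. Then $I\setminus\p I$ is a closed complex submanifold of $Q$. Let $\theta\in\H^*(Q;\Z)$ be its Poincar\'e dual, and let $\kappa$ be the first Chern class of the tautological bundle of $\mathbb P(V)$. Over $I$, this bundle has the section $(\sigma,l)\mapsto\sigma$, which vanishes transversely along $\{0\}\x\mathbb P(V)$. Hence
\begin{equation}\label{eq:key}
\kappa\,\theta=\pt_\T\qquad\text{in }\H^*(Q;\Z)\,,
\end{equation}
where $\pt_\T$ is the point class of $\T$.

By Lemma \ref{lem:continuity} and \eqref{eq:bound}, we have continuous maps
\[
\Phi^i_B:\NN_B\x\CP^i\longrightarrow Q\,,\qquad(x,\Delta)\longmapsto\big(\tau,\Pi\LL(x,\Delta)\big)\,.
\]
That these maps avoid $\p I$ is the only use we make of Proposition \ref{prop:coercive}. Let $\theta_{B,i}\in\H^{\rm even}(\NN_B;\Z)$ be the integral of $(\Phi^i_B)^*\theta$ over $\CP^i$, and put $\theta_{B,-1}:=\pt_\T$.

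\begin{lem}\label{lem:relation}
For $0\leq i\leq\ell(B)$ we have $\kappa_B\,\theta_{B,i}=\theta_{B,i-1}$.
\end{lem}
\begin{proof}
Let $y$ be the hyperplane class of $\CP^i$. The restriction of $\Phi^i_B$ to the hyperplane of divisors containing $0$ is $\Phi^{i-1}_B$. Thus $(\Phi^i_B)^*\theta=\sum_{k=0}^i\theta_{B,k}\,y^k$. Also $(\Phi^i_B)^*\kappa=\kappa_B-y$. Now pull back \eqref{eq:key} and compare the coefficients of $y^i$.
\end{proof}

\section{Virtual classes and the Euler class}\label{sec:virtual}

\subsection{Facts about virtual classes}\label{sec:facts}

Let $X$ be a closed symplectic manifold with a tame almost complex structure. Let $\Mbar_k(\beta)$ be the space of genus zero stable maps in the class $\beta\neq0$ with $k$ marked points. We use the following results. Statement (V3) also involves $\Mbar_3(0)=X$, with its fundamental class.

\begin{enumerate}[(V1)]
\item (\cite{HiS24}, see \cite[Section 2]{Hir23}.) The space $\Mbar_k(\beta)$ has a global Kuranishi chart. That is, it is the quotient, by a compact Lie group $G$, of the zero set of an equivariant section of an oriented vector bundle over an oriented topological $G$-manifold $\TT_k$ with finite stabilizers. There is an equivariant topological submersion $\TT_k\to\FF_k$ to a smooth variety of stable maps to a projective space, in which maps with smooth domain are dense. The chart for $k+1$ is the pullback of the chart for $k$ along the universal curve $\FF_{k+1}\to\FF_k$. The evaluation maps extend to $\TT_k$. Multiplying by the pulled back Thom class and integrating over $\TT_k/G$ defines the virtual class, a functional $\int^\vir$ on $\H^*(\Mbar_k(\beta);\Q)$.

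\item The open set $\Mbar^*$ of regular maps with smooth domain and no automorphisms is an oriented manifold, along which the Kuranishi section is transverse. So on classes coming from $\H^*_c(\Mbar^*)$, the functional $\int^\vir$ is ordinary integration.

\item (Splitting, \cite[Section 3]{Hir23}.) Let $\stab:\Mbar_4(\beta)\to\Mbar_{0,4}\cong S^2$ be the stabilization map, and divide the marked points into two pairs. Then
\[
\stab^*\pt\cap[\Mbar_4(\beta)]^\vir=\sum_{\beta'+\beta''=\beta}\mathrm{gl}_*\big[\Mbar_3(\beta')\x_X\Mbar_3(\beta'')\big]^\vir\,.
\]
Here $\mathrm{gl}$ is the gluing map, and the fiber product carries the product of the virtual classes capped with the Thom class of the diagonal of $X$. This is the splitting axiom before pushing forward to $X^4$.

\item (\cite{AMS21,AMS23}, \cite[Section 9]{AB24}, and \cite[Theorems 1.1 and 1.5]{BX22}.) After stabilization, the chart can be taken smooth and stably complex. The isotropy-free part of the zero set of a small Fukaya--Ono--Parker perturbation is then an integral cycle. This gives a homomorphism $\H^*(\Mbar_k(\beta);\Z)\to\Z$ which is again ordinary integration on classes coming from $\H^*_c(\Mbar^*;\Z)$.
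\end{enumerate}

The quantum product is defined by these virtual classes. We also use the Kontsevich--Manin axioms \cite{Hir23}, the product formula \cite{HiS24}, and the integrality of the three-point invariants in the semipositive case \cite{Hir23}.

We return to $X=\T\x S^2\x M$. Denote the marked points in $\Mbar_3(\beta_B)$ by $x_0,x_1,x_\infty$. Let $z_a$ and $\ev_a$ be the $S^2$-component and the $M$-component of the evaluation map at $x_a$. We put
\[
\MM_B:=\{z_0=0\,,\ z_1=1\,,\ z_\infty=\infty\}\subset\Mbar_3(\beta_B)\,,\qquad\zeta:=z_0^*\pt\cup z_1^*\pt\cup z_\infty^*\pt\,.
\]
For $\gamma\in\H^{\rm even}(\Mbar_3(\beta_B);\Q)$ we define $\langle\gamma\rangle_B\in\H^{\rm even}(M;\Q)$ by
\[
\int_M\langle\gamma\rangle_B\cup c=\int^\vir_{\Mbar_3(\beta_B)}\gamma\cup\zeta\cup\ev_0^*c\qquad\forall c\in\H^*(M;\Q)\,.
\]
The class $\zeta$ is supported on $\MM_B$. So, by the continuity of \v Cech cohomology, $\langle\gamma\rangle_B$ depends only on $\gamma|_{\MM_B}$. Classes on $\NN_B$ are pulled back by forgetting the marked points.

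By \eqref{eq:constant}, the part of $\MM_B$ over $U$ is empty for $B\neq0$. For $B=0$ it is $U\x M$ and consists of regular maps. Thus (V2) gives
\begin{equation}\label{eq:unit}
\langle\pt_\T\rangle_0=1\,,\qquad\langle\pt_\T\rangle_B=0\quad\text{for }B\neq0\,.
\end{equation}

We denote a fourth marked point by $x_\bullet$, and the map which forgets it by $\ft$.

\subsection{Areas of rational curves}

\begin{proof}[Proof of Theorem \ref{thm:main}.(a)]
Let $j$, $p$, and $m$ be as in (a), and carry out the construction above with this $j$. We take $B=0$ and put $\MM^p:=\MM_0\cap\ev_0^{-1}(p)$. We will show that $\LL_0$ has an $m$-th root over $\MM^p$.

For a closed set $D\subset S^2$, let $\CC_D\subset\ft^{-1}(\MM^p)$ be the set where $x_\bullet$ lies over $D$. A fiber of $\CC_{\{0\}}\to\MM^p$ is a point, or the quotient of the bubble tree over $0$ by the automorphism group. This quotient is again a tree of $j$-holomorphic spheres, and it passes through $p$ at the marked point $x_0$. The area of each of its components is the difference of the areas of two connected subtrees through $x_0$, one of them possibly empty. Hence it is divisible by $m$.

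Thus $\ev_\bullet^*e$ vanishes modulo $m$ on each fiber. It also vanishes on the section $x_\bullet=x_0$. The fibers are connected and have $\H^1=0$. By the Leray spectral sequence, $\ev_\bullet^*e=0$ in $\H^2(\CC_{\{0\}};\Z/m)$. By continuity, the same holds on $\CC_D$ for a small disk $D$ about $0$. So there is a line bundle $E'\to\CC_D$ with $(E')^{\otimes m}\cong\ev_\bullet^*E$.

For $x\in\MM^p$ and $z\in D$, the bundle $E'$ is defined on the bubble tree over $z$. Therefore $m$ divides $d_x(z)$. Since $\ell=0$, the numbers $d_x(z)$ are the vanishing orders of a nonzero $u\in\LL_0|_x$. It follows that $u|_D$ has continuous $m$-th roots in $E'$ along the principal component. The multiples of such a root form a complex line $\LL'|_x$.

Evaluation at a point of $D$ that is not a bubble point identifies $\LL'$ locally with a pullback of $E'$. Two such points can be joined by a path that avoids the bubble points, so the transition maps are continuous by Lemma \ref{lem:continuity}. Hence $\LL'$ is a line bundle over $\MM^p$ with $(\LL')^{\otimes m}\cong\LL_0$.

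It follows that $\kappa_0$ is divisible by $m$ on a neighborhood of $\MM^p$ in $\Mbar_3(\beta_0)$. The class $\zeta\cup\ev_0^*\pt_M$ is supported on $\MM^p$. By Lemma \ref{lem:relation}, the integral class
\[
\pt_\T\cup\zeta\cup\ev_0^*\pt_M=\theta_{0,0}\cup\kappa_0\cup\zeta\cup\ev_0^*\pt_M
\]
is therefore divisible by $m$. On the other hand, by \eqref{eq:constant} it is supported at a single point of $\Mbar^*$, and the homomorphism in (V4) takes the value $1$ on it. This is a contradiction.
\end{proof}

\subsection{Quantum multiplication by the Euler class}

\begin{lem}\label{lem:divisor}
For $\gamma\in\H^*(\Mbar_3(\beta_B);\Q)$ we have
\[
\int^\vir_{\Mbar_3(\beta_B)}\gamma\cup\zeta\cup\kappa_B=\int^\vir_{\Mbar_4(\beta_B)}\ft^*(\gamma\cup\zeta)\cup\ev_\bullet^*e\cup\stab^*\pt\,.
\]
\end{lem}
\begin{proof}
We use the charts in (V1). In this proof all $G$-spaces are replaced by their Borel constructions, taken with a compact approximation of $EG$ of high dimension. Rationally, and in the degrees that occur, this gives the cohomology of the quotients. We identify $\Mbar_{0,4}$ with $S^2$ by sending $x_0,x_1,x_\infty$ to $0,1,\infty$. Consider the proper map
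\[
\varpi:=(\ft,\stab):\TT_4\longrightarrow\TT_3\x S^2\,.
\]
On each fiber over $\TT_3$ it contracts all components but one. Over $\MM_B$, the remaining component is the principal one and $\stab$ is the coordinate $z$.

The map $\varpi$ is pulled back from the birational morphism $\FF_4\to\FF_3\x S^2$ of smooth varieties. So it is a homeomorphism over the complement of a closed set $Z$ which is stratified by submanifolds of real codimension at least four. Removing $Z$ does not change $\H^2(\,\cdot\,;\Z)$. Hence $\ev_\bullet^*E$ extends from the complement of $Z$ to a line bundle $\widehat E$ on $\TT_3\x S^2$, and $c_1(\widehat E)$ is the Gysin image $\varpi_!(\ev_\bullet^*e)$.

On fibers with smooth domain, $\widehat E$ has degree $e(B)=\ell$. Thus $\widehat E\cong\KK\boxtimes\OO(\ell)$ for a line bundle $\KK\to\TT_3$, and
\[
\ft_!(\ev_\bullet^*e\cup\stab^*\pt)=c_1(\KK)\,.
\]
The Thom class on $\TT_4$ is pulled back from $\TT_3$. By the projection formula, the right-hand side in the lemma equals $\int^\vir\gamma\cup\zeta\cup c_1(\KK)$. It remains to show that $\KK\cong\LL_B$ over $\MM_B$, where $\MM_B$ now stands for its preimage in the zero set of the chart.

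Let $W\subset\MM_B\x S^2$ be the open set of pairs $(x,z)$ with $z\neq0$ and $d_x(z)=0$. Over $W$ we have isomorphisms
\[
\LL_B\longrightarrow\ev_\bullet^*E=\widehat E\longrightarrow\KK\,.
\]
The first is $u\mapsto u(z)$, which is continuous by Lemma \ref{lem:continuity}. The second is division by a section of $\OO(\ell)$ that vanishes only at $0$. Their composition is a nowhere vanishing section $f$ of $\mathrm{Hom}(\LL_B,\KK)$ over $W$.

We claim that $f(x,\cdot)$ has winding number zero about each puncture $z'$. Let $D$ be a small disk about $z'$. For $x'\in\TT_3$ near $x$, we compare the Chern number of $\ev_\bullet^*E$ on $\varpi^{-1}(\{x'\}\x D)$ with that of $\widehat E$ on $\{x'\}\x D$. Both are taken relative to the same trivialization on the boundary circle, chosen continuously in $x'$. These two integers are locally constant in $x'$. They agree on the dense set where the domain is smooth, so they agree at $x$. Relative to $u|_{\p D}$, the first one is the vanishing order of $u$ at $z'$ minus $d_x(z')$. By \eqref{eq:divisor}, this is $\ell$ if $z'=0$, and zero otherwise. The claim follows.

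So, in any basis of $\mathrm{Hom}(\LL_B,\KK)|_x$, the function $f(x,\cdot)$ has a logarithm on the punctured sphere. Choose a finite partition of unity $\{\rho_a\}$ on $\MM_B$ and points $w_a\in S^2$ with $\mathrm{supp}\,\rho_a\x\{w_a\}\subset W$. Since $\sum\rho_a=1$, the section
\[
x\longmapsto\exp\sum_a\rho_a(x)\log f(x,w_a)
\]
depends neither on the basis nor on the branch of the logarithm. It is continuous, because locally in $x$ the relevant points $w_a$ can be joined by fixed paths inside $W$. It vanishes nowhere, so $\KK\cong\LL_B$.
\end{proof}

For $\gamma\in\H^*(M;\Q)$ we write $e*\gamma=\sum_A(e*\gamma)_AT^A$.

\begin{lem}\label{lem:product}
For $0\leq i\leq\ell(B)$ we have
\[
\langle\theta_{B,i-1}\rangle_B=\sum_{\om(A)\geq0}\big(e*\langle\theta_{B-A,i}\rangle_{B-A}\big)_A\,.
\]
\end{lem}
\begin{proof}
Let $c\in\H^*(M;\Q)$. By Lemmas \ref{lem:relation} and \ref{lem:divisor}, the pairing of the left-hand side with $c$ is
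\[
\int^\vir_{\Mbar_4(\beta_B)}\ft^*(\theta_{B,i}\cup\zeta\cup\ev_0^*c)\cup\ev_\bullet^*e\cup\stab^*\pt\,.
\]
We apply (V3), with $x_1,x_\infty$ on the first factor and $x_0,x_\bullet$ on the second. One of the classes $\beta',\beta''$ has degree one over $S^2$, and the other has degree zero. If $\beta'$ has degree zero, then $z_1=z_\infty$ and the pullback of $\zeta$ vanishes. So we may assume that $\beta''=A\in\H_2(M;\Z)$ with $\om(A)\geq0$, and $\beta'=\beta_{B-A}$.

We regard the node as the marked point $x_0$ of the first factor. The second factor lies in a single fiber over $\T\x S^2$, so $\zeta$ pulls back to the class $\zeta$ of the first factor. Suppose that the first factor lies in $\MM_{B-A}$. Then gluing does not change $\tau$ or $q$. It increases $d_x(0)$ by $\om(A)$ and decreases $\ell$ by $\om(A)$, so the divisor \eqref{eq:divisor} is unchanged. Thus $\Phi^i_B$ of the glued curve equals $\Phi^i_{B-A}$ of the first factor. In the presence of $\zeta$, we may therefore replace $\theta_{B,i}$ by $\theta_{B-A,i}$.

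The second factor now carries only the insertions $c$ and $e$. By the product formula, it contributes the class $(e*c)_A$ at the node. Hence the term belonging to $A$ is
\[
\int_M\langle\theta_{B-A,i}\rangle_{B-A}\cup(e*c)_A=\int_M\big(e*\langle\theta_{B-A,i}\rangle_{B-A}\big)_A\cup c\,.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}.(b)]
For $i\geq0$ we put
\[
a_i:=\sum_{\om(B)\leq-i}\langle\theta_{B,i}\rangle_B\,T^B\in\QH^{\rm even}(M;\Q)\,,
\]
and we put $a_{-1}:=1$. These are finite sums, and $a_i=0$ for all $i\geq i_0$, for some $i_0\geq1$. By Lemma \ref{lem:product} and \eqref{eq:unit}, the elements $a_{i-1}$ and $e*a_i$ have the same coefficient of $T^B$ whenever $\om(B)\leq-i$. In other words,
\begin{equation}\label{eq:remainder}
b_i:=a_{i-1}-e*a_i\qquad\text{satisfies}\qquad\mathfrak v(b_i)\geq1-i\,.
\end{equation}
In particular $e*a_0=1-b_0$, and $1-b_0$ is inverted by a geometric series of valuation zero. So $e$ is invertible.

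The sum $\sum_{i=0}^{i_0}e^i*b_i$ telescopes to $1$. With $b_i':=b_i*(1-b_0)^{-1}$, we get
\[
e^{-k}=\sum_{i=1}^{i_0}e^{-(k-i)}*b'_i\,,\qquad\mathfrak v(b_i')\geq1-i\,.
\]
Thus the numbers $\rho_k:=\mathfrak v(e^{-k})+k$ satisfy $\rho_k\geq1+\min\{\rho_{k-1},\dots,\rho_{k-i_0}\}$. They tend to $+\infty$, so $\mathfrak v(e^{-k})>-k$ for all large $k$. This contradicts (b).
\end{proof}

\subsection{The semipositive case}\label{sec:semipositive}

\begin{proof}[Proof of Theorem \ref{thm:main}.(c)]
It suffices to choose $j$ and $\eta$ so that $a_0$ is integral. Then $b_0$ in \eqref{eq:remainder} is integral, and so is $e^{-1}=a_0*(1-b_0)^{-1}$.

We choose $j$ generic. By semipositivity and \cite[Chapter 6]{MS12}, the following holds for $A\neq0$ and $k\in\{1,2\}$. The image in $M^k$ of the space of $k$-pointed genus zero stable $j$-holomorphic maps in the class $A$ is covered by finitely many smooth maps from manifolds of dimension at most
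\begin{equation}\label{eq:dimension}
2n+2c_1^{TM}(A)+2k-6\,.
\end{equation}

For $\tau\notin U$, the variation of $\eta$ along a graph is an arbitrary $(0,1)$-form. For $\tau\in U$ we have \eqref{eq:constant}. So the Sard--Smale theorem gives a small $\eta$ with the following two properties.
\begin{itemize}
\item For each $B'$ with $\om(B')\leq0$, the pairs $(\tau,q)$ solving \eqref{eq:base} in the class $B'$ are regular. They form a manifold of dimension $\dim\T+2n+2c_1^{TM}(B')$.
\item For $\om(B')<0$, the evaluation of $q$ at $0$ and at finitely many variable, distinct, nonzero points of $S^2$ is transverse to all the incidence conditions given by the maps in \eqref{eq:dimension}.
\end{itemize}

Fix $B$ and put $\delta:=\dim\T+2n+2c_1^{TM}(B)$. The open set $\MM_B^*\subset\MM_B$ of maps with smooth domain lies in $\Mbar^*$. We estimate the dimension of the compact set
\[
S:=(\Phi^0_B,\ev_0)(\MM_B\setminus\MM_B^*)\subset Q\x M\,.
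\]
Fix the classes of the bubble trees. Then $\Phi_B^0$ is a smooth function of $\tau$, $q$, and the positions of the trees.

Consider a tree of class $A$ over a nonzero point. It lowers the dimension of the space of principal components by $2c_1^{TM}(A)$, and its position adds $2$. The condition that it meets the graph adds at most $2c_1^{TM}(A)-4$, by \eqref{eq:dimension} with $k=1$. A tree of class $A$ over $0$ contains $x_0$. It lowers the dimension by $2c_1^{TM}(A)$ and adds at most $2c_1^{TM}(A)-2$, by \eqref{eq:dimension} with $k=2$. So every tree costs at least two dimensions.

Hence $S$ is covered by countably many smooth images of manifolds of dimension at most $\delta-2$. Its Hausdorff dimension, and therefore its covering dimension, is at most $\delta-2$. In particular $\H^\delta(S;\Z)=0$.

Let $c\in\H^*(M;\Z)$ be such that $\theta_{B,0}\cup\ev_0^*c$ has degree $\delta$. This integral class is pulled back from $Q\x M$, so it vanishes on $\MM_B\setminus\MM_B^*$. Since $\zeta$ is supported on $\MM_B$, its product with $\zeta$ comes from $\H^*_c(\Mbar^*;\Z)$. By (V2), $\int_M\langle\theta_{B,0}\rangle_B\cup c$ is an integer. Poincar\'e duality now shows that $a_0$ is integral.
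\end{proof}

Together with Lemma \ref{lem:crossing}, this completes the proof of Theorem \ref{thm:main}.

\section{Applications and examples}

\subsection{Geometric criteria}

\begin{proof}[Proof of Corollary \ref{cor:main}]
In case (i), some $m\geq2$ divides the area of every sphere, and Theorem \ref{thm:main}.(a) applies. The reformulation in terms of fibers follows from the homotopy sequence of $\Sigma\to M$.

For the other cases, suppose that the crossing property fails. By Theorem \ref{thm:main}.(b), $e$ is invertible and $\mathfrak v(e^{-k})>-k$ for some $k\geq1$. For $0\neq\gamma\in\H^*(M;\Q)$, the identity $\gamma=e^{-k}*(e^k*\gamma)$ then gives
\begin{equation}\label{eq:growth}
\mathfrak v(e^k*\gamma)<k\,.
\end{equation}

In case (ii), all genus zero invariants with a point insertion and $A\neq0$ vanish. So $e*\pt_M=0$, which contradicts \eqref{eq:growth}.

In case (iii), a nonzero term $\gamma_AT^A$ of $e^k*\pt_M$ has $\deg\gamma_A=2n+2k-2c_1^{TM}(A)\leq2n$. Moreover, $A$ is a sum of classes of $j$-holomorphic spheres. Hence $\om(A)\geq c_1^{TM}(A)\geq k$, which again contradicts \eqref{eq:growth}.

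In case (iv), we substitute $T^A\mapsto t^{\om(A)}$. This does not decrease valuations, so \eqref{eq:growth} holds for the resulting product on $\H^*(M;\Q((t)))$. Let $\gamma$ be the Poincar\'e dual of the Lagrangian sphere. Since $n$ is even, $\gamma$ has self-intersection $\pm2$, and the Dehn twist acts on cohomology as the reflection whose $(-1)$-eigenspace is spanned by $\gamma$. The Dehn twist preserves the specialized product and fixes $e$. Therefore $e*\gamma=f\gamma$ for some $f\in\Q[[t]]$. The constant term of $f$ vanishes, because $e\cup\gamma$ and $\gamma$ have different degrees. So $\mathfrak v(e^k*\gamma)\geq k$, a contradiction.
\end{proof}

\subsection{Dimension five}

\begin{proof}[Proof of Theorem \ref{thm:five}]
Suppose first that the crossing property fails, and fix a compatible $j$. By Corollary \ref{cor:main}.(iii), some $j$-holomorphic sphere has $c_1^{TM}>\om$.

We use Zhang's cone theorem \cite[Theorem 1.1]{Zha17}. It says that the closed cone of $j$-holomorphic curves is generated by its part on which $c_1^{TM}\leq0$ together with certain embedded spheres. Each of these spheres is an exceptional sphere, a fiber of an $S^2$-bundle structure on $M$, or a line in $M=\CP^2$. Their Chern numbers are $1$, $2$, and $3$ respectively. Since $\om\geq0$ on the cone, one of them has $c_1^{TM}>\om\geq1$. So it is a fiber of area one, or a line of area one or two. Lines of area two are excluded by Corollary \ref{cor:main}.(i). The product $S^2\x S^2$ with equal areas contains the antidiagonal as a Lagrangian sphere, and is excluded by Corollary \ref{cor:main}.(iv). Hence $M$ is as in (a) or (b).

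Conversely, in case (a) the space $\Sigma$ is the standard $S^5$, which is non-orderable by \cite{EKP06}.

In case (b), let $g$ be the genus of the base and $d:=\int_M\om^2\geq1$. The dual of $[\om]$ is represented by a smooth section with self-intersection $d$. By \cite{LM96}, cohomologous symplectic forms on a ruled surface are diffeomorphic. So $g$ and $d$ determine $(M,\om)$, and also $\Sigma$, since $\H^2(M;\Z)$ is torsion free. For $g=0$ we have $d\geq2$, with equality only for the excluded product. Thus $d+2g-2>0$.

Let $\VV_1$ be a line bundle of degree $d$ on a curve of genus $g$. We choose non-split extensions
\[
0\longrightarrow\OO\longrightarrow\VV_{k+1}\longrightarrow\VV_k\longrightarrow0\,,\qquad k=1,2\,.
\]
They exist because $h^1(\VV_k^*)\geq d+k(g-1)>0$. We claim that all nonzero quotient bundles of $\VV_k$ have positive degree. Let $\mathcal Q$ be a nonzero quotient bundle of $\VV_{k+1}$. If $\OO\to\mathcal Q$ is zero, then $\mathcal Q$ is a quotient of $\VV_k$. Otherwise $\mathcal Q/\OO$ is a quotient sheaf of $\VV_k$, and it is nonzero because the extension does not split. In both cases $\deg\mathcal Q>0$ by induction. Hence $\VV_3$ is ample \cite{Har71} and has a Griffiths positive metric \cite{CF90}.

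This metric makes $\OO(1)$ positive on the $\CP^2$-bundle $\mathbb P(\VV_3)$ of quotient lines. The inclusion $\OO\to\VV_3$ gives a section $s$ of $\OO(1)$ with zero set $\mathbb P(\VV_2)$. With the curvature form, $\mathbb P(\VV_2)$ has fibers of area one and $\int\om^2=d$, so it is $(M,\om)$. The function $-\log|s|^2$ makes the complement a Stein threefold whose ideal contact boundary is $\Sigma$, see \cite{Bir01}.

On each fiber $\C^2$ of the complement, this function has exactly one critical point, which is a nondegenerate minimum. After a small perturbation, all its critical points therefore have index at most two, and the Stein manifold is subcritical. (This is the kind of subcritical polarization studied in \cite{BC01}.) By \cite[Theorem 14.16]{CE12}, it is deformation equivalent to $W\x\C$ with $W$ a Weinstein manifold of finite type and dimension four. By \cite[Theorem 1.5]{HeS24}, the ideal boundary of $W\x\C$ is non-orderable whenever $W$ is Weinstein of finite type and dimension at least four.
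\end{proof}

\subsection{An orderable space with invertible Euler class}

\begin{proof}[Proof of Proposition \ref{prop:example}]
Let $N$ be an abelian surface with a very ample class $a$. Let $x$ and $y$ be the hyperplane classes of $\CP^2$ and $\CP^1$. We take a general hypersurface
\[
M=\{s_0w_0+s_1w_1+s_2w_2=0\}\subset\CP^2\x\CP^1\x N
\]
in the class $x+y+a$. Here the $w_i$ are coordinates on $\CP^2$, and the $s_i$ are sections of a line bundle of class $y+a$ on $\CP^1\x N$. For any $k\geq1$, let $\om$ be the restriction of a K\"ahler form in the class $x+y+ka$, and let $e=-(x+y+ka)$. On $\pi_2(M)$, the class $c_1^{TM}=2x+y-a$ agrees with the K\"ahler class $2x+y+a$. So $\om$ is deformation equivalent to a spherically monotone form, and the quantum product is integral.

\emph{Orderability.} The sections $s_i$ have $3\int_Na^2\geq2$ common zeros. Over two of them, $M$ contains disjoint planes $P_1$ and $P_2$, which are homologous in the ambient space. Their normal bundles in $M$ are $\Omega^1_{\CP^2}(1)$, so $P_1\cdot P_1=1$. Hence $[P_1]-[P_2]$ is a nonzero class in the vanishing homology of $M$. The vanishing homology is spanned by the vanishing cycles of a Lefschetz pencil \cite[Chapter 2]{Voi03}, and these are represented by Lagrangian spheres. By Corollary \ref{cor:main}.(iv), $\Sigma$ is orderable.

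\emph{Invertibility.} By the Lefschetz hyperplane theorem, the class of a rational curve in $M$ is a nonnegative combination of $F$ and $S$, the classes of lines in $\CP^2$ and in $\CP^1$. Both have area one, and their Chern numbers are $2$ and $1$. Put $q_F:=T^F$ and $q_S:=T^S$. By the divisor axiom, quantum multiplication by $a$ is classical, so $a$ is nilpotent. We claim that
\begin{equation}\label{eq:relations}
y*y=q_S\,(x-y+a)\,,\qquad x*x*x=q_F\,(x+y+a)+q_Fq_S\,.
\end{equation}
All the curves counted below are embedded, with normal bundles whose summands have degree at least $-1$. So they are regular.

The projection $M\to\CP^2\x N$ is a blow-up along a smooth center of codimension two. The curves of class $S$ are the fibers of its exceptional divisor, which has class $x+a-y$. Curves of class $2S$ miss a general point, and $y\cdot F=0$. This gives the first relation.

Since $x\cdot S=0$, and exactly one curve of class $F$ passes through a general point, we have $x*x=x\cup x+q_F$. Only $F$ and $F+S$ contribute to $x*(x\cup x)$. The curves of class $F$ that meet $\{w\}\x\CP^1\x N$, for a general $w\in\CP^2$, sweep out the divisor $\{\sum s_iw_i=0\}$, which has class $y+a$. The curves of class $F+S$ through a general point lie in a general fiber of $M\to N$. This fiber is a one-point blow-up of $\CP^2$, in which $F+S$ is the class of a line and $x\cup x$ is the class of a point. So the count is one. This gives the second relation.

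Let $\mathcal R$ be the commutative subalgebra generated by $x,y,a$ over the integral Novikov ring. In $\mathcal R/(a,x+y)$, the relations \eqref{eq:relations} become $x^2=2q_Sx$ and $x^3=q_Fq_S$. So $x$ is a unit, $x=2q_S$, and $1-8T^{2S-F}=0$. But $1-8T^{2S-F}$ is a unit of the integral Novikov ring, because $\om(2S-F)=1$. Hence the quotient is the zero ring. As $a$ is nilpotent, $x+y+ka$ is a unit in $\mathcal R$, and therefore $e$ is invertible in $\QH(M;\Z)$.
\end{proof}

\end{document}
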